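\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Sharp volume comparison of small balls along geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, under a lower bound of Ricci curvature, the volume ratio of a ball is a $W^{1,2}$ function of its center along the interior of a minimizing geodesic, uniformly in the radius. Hence it varies at the H\"older rate $1/2$. We show that this rate is optimal in every dimension $n\ge3$, which disproves the Lipschitz rate conjectured by Naber. We also find the same sharp rate for the density of a collapsed limit measure, and prove that the logarithm of the volume of small balls has uniformly bounded mean oscillation.
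\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we compare the volumes of two balls which have the same small radius and distant centers, on a manifold with Ricci curvature bounded from below. For balls of radius $r$ at distance one, the Bishop-Gromov theorem loses a factor $r^{-n}$. Our estimates are independent of $r$. As the main application, we settle Naber's conjecture on the rate at which the volume changes along a geodesic. The conjectured Lipschitz rate is false, and on non-collapsed spaces the correct rate is H\"older with exponent $1/2$; see Corollary \ref{cor: noncollapsed} and Theorem \ref{thm: examples} below.

All manifolds are complete and connected, and all geodesics have unit speed. By a \emph{limit space} $(X,d,\nu)$ we mean a pointed measured Gromov-Hausdorff limit of $n$-manifolds $(M_i,p_i)$ with a uniform lower Ricci bound, where $\nu$ is the limit of the measures $\vol/\vol(B(p_i,1))$. Unless stated otherwise, the bound is $\Ric\ge-(n-1)$. A point is \emph{$k$-regular} if all its tangent cones are $\mathbb{R}^k$. The structure theory of these spaces was developed by Cheeger-Colding \cite{CC96, CC97, CC00}. A link between small balls at distant points was found by Colding-Naber.

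\begin{theorem}[Colding-Naber \cite{CN12}]\label{thm: CN}
There are positive constants $\alpha(n)$, $r_0(n)$ and $C(n)$ such that, if $\Ric\ge-(n-1)$ on $M^n$ and $\gamma:[-2,2]\to M$ is a minimizing geodesic, then
$$d_{GH}\big(B(\gamma(s),r),B(\gamma(t),r)\big)\le C(n)\,r\,|s-t|^{\alpha(n)}$$
for all $s,t\in[-1,1]$ and $r\le r_0(n)$.
\end{theorem}

They also proved that the volumes of these balls are comparable, and deduced that a limit space has the same dimension almost everywhere. Their examples show that tangent cones may vary no better than $C^{1/2}$ along a geodesic. Kapovitch-Li \cite{KL18} studied the continuity of the tangent cones as metric measure spaces. Deng \cite{De20} extended Theorem \ref{thm: CN} to RCD spaces and proved that geodesics in these spaces, in particular in limit spaces, do not branch.

The Ricci curvature controls the volume element more directly than it controls the metric, so one may expect the volume of a ball to vary more regularly than its shape. Naber made the following conjecture.

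\begin{conjecture}[{Naber \cite[Conjecture 3.3 (1)]{Na20}}]\label{conj: Naber}
Let $(X,d,\nu)$ be a limit of $n$-manifolds with $\Ric\ge-\lambda$, and let $\gamma:(-2,2)\to X$ be a minimizing geodesic. Then, for $s,t\in(-1,1)$,
\begin{equation}\label{e: Lipschitz}
\bigg|\frac{\nu(B(\gamma(s),r))}{\nu(B(\gamma(t),r))}-1\bigg|\le C(n,\lambda)\,|s-t|.
\end{equation}
\end{conjecture}

The term $-1$ is omitted in the formula printed in \cite{Na20}, but the case $s=t$ shows that it is intended. The range of $r$ is not specified there. One can ask for (\ref{e: Lipschitz}) at all radii $r\le r_0(n,\lambda)$, or only in the limit $r\to0$. We will treat both readings.

Our main estimate is the following.

\begin{theorem}\label{thm: main}
Let $M^n$ satisfy $\Ric\ge-(n-1)$ and let $\gamma:[-\frac32,\frac32]\to M$ be a minimizing geodesic. Then, for any $0<r\le1$,
\begin{equation}\label{e: main}
\int_{-1}^1\bigg|\frac{d}{dt}\,\frac{\vol(B(\gamma(t),r))}{r^n}\bigg|^2dt\le C(n).
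\end{equation}
\end{theorem}

\begin{corollary}\label{cor: noncollapsed}
Let $(X,d,\nu,p)$ be a limit of $(M_i^n,p_i)$ with $\vol(B(p_i,1))\ge v>0$, and let $\gamma:(-2,2)\to X$ be a minimizing geodesic with $\gamma(0)=p$. Then
$$\bigg|\frac{\nu(B(\gamma(s),r))}{\nu(B(\gamma(t),r))}-1\bigg|\le \frac{C(n)}{v}\,|s-t|^{1/2}$$
for all $s,t\in[-1,1]$ and $0<r\le1$.
\end{corollary}

The estimate (\ref{e: main}) holds on collapsed manifolds too, but there the normalization by $r^n$ makes it weak. In that case we prove a $W^{1,2}$ estimate for a smoothed logarithm of the volume; see Lemma \ref{lem: smoothed}. It has the following consequence, which needs no lower volume bound.

\begin{theorem}\label{thm: collapsed}
Let $(X,d,\nu)$ be any limit space and let $\gamma:(-2,2)\to X$ be a minimizing geodesic. If $s,t\in[-1,1]$ and the points $\gamma(s)$, $\gamma(t)$ are $k$-regular, then
$$\limsup_{r\to0}\bigg|\log\frac{\nu(B(\gamma(s),r))}{\nu(B(\gamma(t),r))}\bigg|\le C(n)\,|s-t|^{1/2}.$$
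\end{theorem}

The next theorem shows that the exponent $1/2$ is optimal in both results. In particular, Conjecture \ref{conj: Naber} fails in both readings.

\begin{theorem}\label{thm: examples}
For any $n\ge3$ and $\lambda>0$ there are positive constants $c$, $v$ and $T_0<1$ such that the following holds for every $0<T\le T_0$.
\begin{itemize}
\item[{\rm(i)}] For every sufficiently small $r>0$ there is an $n$-manifold with $\Ric\ge-\lambda$, containing a line $\gamma$, such that $\vol(B(\gamma(0),1))\ge v$ and
$$\frac{\vol(B(\gamma(T),r))}{\vol(B(\gamma(0),r))}\ge1+c\sqrt T.$$
\item[{\rm(ii)}] There is a limit of $n$-manifolds with $\Ric\ge-\lambda$, containing a line $\gamma$ of $(n-1)$-regular points, such that
$$\lim_{r\to0}\frac{\nu(B(\gamma(T),r))}{\nu(B(\gamma(0),r))}\ge1+c\sqrt T.$$
\end{itemize}
\end{theorem}

One ingredient of Theorem \ref{thm: collapsed} also gives a comparison in which no geodesic appears. It says that most small balls of a given radius have comparable volumes.

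\begin{theorem}\label{thm: BMO}
Let $M^n$ satisfy $\Ric\ge-(n-1)$. For any ball $B\subset M$ of radius at most $1$ and any $0<r\le1$,
\begin{equation}\label{e: BMO}
\fint_B\fint_B\bigg|\log\frac{\vol(B(x,r))}{\vol(B(y,r))}\bigg|^2dx\,dy\le C(n).
\end{equation}
\end{theorem}

By \cite{CC00} and \cite[Theorem 4.1]{AHT18}, for $\nu$-almost every point $x$ of a limit space there is an integer $k(x)$ such that the density
$$\vartheta(x)=\lim_{r\to0}r^{-k(x)}\nu(B(x,r))$$
exists in $(0,\infty)$. Theorem \ref{thm: BMO} is an effective form of the theorem of Colding-Naber that $k(x)$ is constant almost everywhere. It implies that theorem, and it also controls the density.

\begin{corollary}\label{cor: density}
On any limit space, $\log\vartheta$ has bounded mean oscillation: for each ball $B$ of radius at most $1$,
$$\fint_B\fint_B|\log\vartheta(x)-\log\vartheta(y)|^2\,d\nu(x)\,d\nu(y)\le C(n).$$
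\end{corollary}

\begin{remark}
The mean oscillation cannot be replaced by the oscillation. In the spaces of Theorem \ref{thm: examples} (ii), the density is not locally bounded away from zero; see (\ref{e: density}).
\end{remark}

The paper is organized as follows. In Section 2 we recall the Hessian estimate of Colding-Naber for the heat flow of a distance function, in the form we need. In Section 3 we prove Theorem \ref{thm: main}. The main point is to differentiate the volume itself, using a vector field which joins the heat flow approximations of all scales below $r$. In Section 4 we prove Theorems \ref{thm: collapsed} and \ref{thm: BMO}. In Section 5 we construct the examples. In Section 6 we point out what remains open.

\section{Heat flow of the distance function}

In Sections 2-4, $M$ is an $n$-manifold with $\Ric\ge-\Lambda$, where $\Lambda=n-1$, and $C$ denotes positive constants depending only on $n$. We use the Bishop-Gromov volume comparison without further mention.

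\subsection{Basic estimates}

Let $H(x,y,\tau)$ be the heat kernel and $P_\tau$ the heat semigroup. For any Lipschitz function $f$ we have the Bakry-\'Emery estimate, cf. \cite{BGL14},
\begin{equation}\label{e: BE}
|\nabla P_\tau f|^2\le e^{2\Lambda\tau}P_\tau|\nabla f|^2.
\end{equation}
We need three standard consequences of the work of Li-Yau \cite{LY86}. Let $0<r\le1$. The Harnack inequality gives
\begin{equation}\label{e: Harnack}
H(x,y',\tau')\le C\,H(x,y,\tau)
\end{equation}
whenever $r^2\le\tau'\le\tau-r^2$, $\tau\le5r^2$ and $d(y,y')\le5r$. The Gaussian bounds give
\begin{equation}\label{e: lower}
H(x,y,2r^2)\ge\frac{C^{-1}}{\vol(B(x,2r))},\quad\forall y\in B(x,2r),
\end{equation}
and
\begin{equation}\label{e: moment}
\int_Md(x,y)^2H(x,y,r^2)\,dy\le Cr^2.
\end{equation}

\subsection{Hessian estimate along a geodesic}

The estimates of this subsection are essentially those of Section 2 in \cite{CN12}. We include the proofs, which are short.

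Let $\gamma:[-\frac32,\frac32]\to M$ be a minimizing geodesic from $p$ to $q$. Fix a smooth function $\psi$ on $[0,\infty)$ with $0\le\psi'\le1$, which is constant on $[0,\frac18]$ and satisfies $\psi(s)=s$ for $s\ge\frac14$. Then $\psi(s)\ge s$. Put
$$b=\psi(d(p,\cdot))-\tfrac32,\qquad b^-=\tfrac32-\psi(d(q,\cdot)),\qquad u_\tau=P_\tau b.$$
By (\ref{e: BE}) we have $|\nabla u_\tau|\le e^{\Lambda\tau}$. So the function
$$D_\tau(t)=e^{\Lambda\tau}-\langle\nabla u_\tau,\gamma'(t)\rangle,\quad |t|\le1,$$
is nonnegative.

\begin{lemma}
For $0<\tau\le5$ we have
\begin{equation}\label{e: defect}
\int_{-1}^1D_\tau(t)\,dt\le C\tau.
\end{equation}
Moreover, at the point $\gamma(t)$,
\begin{equation}\label{e: Bochner}
2\int_0^\tau P_{\tau-\sigma}|\nabla^2u_\sigma|^2\,d\sigma\le e^{2\Lambda\tau}-|\nabla u_\tau|^2\le CD_\tau(t)
\end{equation}
and
\begin{equation}\label{e: direction}
|\nabla u_\tau-\gamma'(t)|^2\le2D_\tau(t)+C\tau^2.
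\end{equation}
\end{lemma}
\begin{proof}
The triangle inequality gives $b^-\le b$. The Laplacian comparison gives $\triangle b\le C$ and $\triangle b^-\ge-C$ on $M$ in the sense of distributions. Thus
$$b^--C\tau\le P_\tau b^-\le u_\tau\le b+C\tau.$$
For $|t|\le1$, both $b$ and $b^-$ equal $t$ at $\gamma(t)$, so $|u_\tau(\gamma(t))-t|\le C\tau$. Therefore
$$\int_{-1}^1D_\tau\,dt=2e^{\Lambda\tau}-u_\tau(\gamma(1))+u_\tau(\gamma(-1))\le C\tau.$$

Next, the function $1-e^{-2\Lambda\sigma}|\nabla u_\sigma|^2$ is nonnegative, and by the Bochner formula
$$(\partial_\sigma-\triangle)\big(1-e^{-2\Lambda\sigma}|\nabla u_\sigma|^2\big)\ge2e^{-2\Lambda\sigma}|\nabla^2u_\sigma|^2.$$
By the maximum principle on an exhaustion of $M$, a nonnegative supersolution dominates the Duhamel integral of its source. This gives the first inequality of (\ref{e: Bochner}). The second follows from $|\nabla u_\tau|^2\ge(e^{\Lambda\tau}-D_\tau)^2$. Finally,
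$$|\nabla u_\tau-\gamma'|^2\le e^{2\Lambda\tau}-2(e^{\Lambda\tau}-D_\tau)+1=2D_\tau+(e^{\Lambda\tau}-1)^2,$$
which gives (\ref{e: direction}).
\end{proof}

For $0<r\le1$ we define
$$E_r(t)=\bigg(\frac1{r^2}\int_0^{2r^2}\big(P_{2r^2}|\nabla^2u_\sigma|^2\big)(\gamma(t))\,d\sigma\bigg)^{1/2}.$$

\begin{corollary}
For any $0<r\le1$ we have
\begin{equation}\label{e: E}
\int_{-1}^1E_r(t)^2\,dt\le C
\end{equation}
and
\begin{equation}\label{e: E ball}
\frac1{r^2}\int_0^{2r^2}\fint_{B(\gamma(t),2r)}|\nabla^2u_\sigma|^2\,dy\,d\sigma\le CE_r(t)^2.
\end{equation}
\end{corollary}
\begin{proof}
When $\sigma\le2r^2$, (\ref{e: Harnack}) gives $P_{2r^2}\le CP_{5r^2-\sigma}$ on nonnegative functions. So $E_r^2\le Cr^{-2}D_{5r^2}$ by (\ref{e: Bochner}), and (\ref{e: E}) follows from (\ref{e: defect}). The estimate (\ref{e: E ball}) follows from (\ref{e: lower}).
\end{proof}

\section{Proof of Theorem \ref{thm: main}}

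We keep the notation of Section 2. Fix $r\le1$ and $t\in[-1,1]$, and write $x=\gamma(t)$. For $j\ge0$ put
$$r_j=2^{-j}r,\qquad h_j=\frac1{r_j^2}\int_{r_j^2}^{2r_j^2}u_\sigma\,d\sigma,\qquad w_j=h_j-h_{j+1},$$
and
$$G_j=|\nabla^2h_j|+r_{j+2}^{-1}|\nabla w_j|.$$

\begin{lemma}
For every $j\ge0$,
\begin{equation}\label{e: G}
\int_{B(x,r_j)}G_j\le C\,r_j^n\,E_{r_j}(t).
\end{equation}
\end{lemma}
\begin{proof}
Write $E=E_{r_j}(t)$. By (\ref{e: E ball}) and Jensen's inequality,
$$\fint_{B(x,2r_j)}\big(|\nabla^2h_j|^2+|\nabla^2h_{j+1}|^2\big)\le CE^2.$$
In particular the average of $|\triangle w_j|^2$ over $B(x,2r_j)$ is at most $CE^2$. The heat equation gives
$$|w_j|\le\int_{r_j^2/4}^{2r_j^2}|\triangle u_\sigma|\,d\sigma,$$
so the average of $w_j^2$ over the same ball is at most $Cr_j^4E^2$. Let $\chi$ be a cut-off function supported in $B(x,2r_j)$, with $0\le\chi\le1$, $\chi=1$ on $B(x,r_j)$ and $|\nabla\chi|\le2/r_j$. Integration by parts gives
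$$\int\chi^2|\nabla w_j|^2\le2\int\chi^2|w_j||\triangle w_j|+4\int|\nabla\chi|^2w_j^2\le Cr_j^2E^2\vol(B(x,2r_j)).$$
The lemma follows from the Cauchy-Schwarz inequality and the bound $\vol(B(x,2r_j))\le Cr_j^n$.
\end{proof}

The next lemma compares the angle between $\gamma$ and a radial geodesic with the radial derivative of $h_0$ at the other end.

\begin{lemma}
Let $c:[0,\rho]\to M$ be a minimizing geodesic with $c(0)=x$ and $r/2\le\rho\le r$. Then
\begin{equation}\label{e: angle}
\big|\langle\nabla h_0,c'(\rho)\rangle-\langle\gamma'(t),c'(0)\rangle\big|\le\sum_{j\ge0}\int_{r_{j+2}}^{\min(r_j,\rho)}G_j(c(s))\,ds.
\end{equation}
\end{lemma}
\begin{proof}
Define a continuous, piecewise smooth vector field $V$ along $c|_{(0,\rho]}$ by $V=\nabla h_0$ for $s\ge r_1$, and
$$V=\nabla h_{j+1}+\Big(\frac{s}{r_{j+2}}-1\Big)\nabla w_j,\quad\mbox{for }r_{j+2}\le s\le r_{j+1}.$$
On this interval $V$ is a convex combination of $\nabla h_j$ and $\nabla h_{j+1}$. Hence, for almost every $s$,
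$$|\nabla_{c'}V|\le\sum_{j\ge0}G_j(c(s))\,\mathbf{1}_{[r_{j+2},r_j]}(s).$$
Since $\gamma$ is minimizing beyond $x$, the point $x$ is not in the cut locus of $p$, and $b$ is smooth near $x$. By local parabolic regularity, $u_\sigma\to b$ in $C^1$ near $x$ as $\sigma\to0$. So $V(s)\to\nabla b(x)=\gamma'(t)$ as $s\to0$. Integrating $\frac{d}{ds}\langle V,c'\rangle$ gives (\ref{e: angle}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
For $0<\epsilon<r/2$, let $\phi_\epsilon$ be equal to $1$ on $[0,r-\epsilon]$, equal to $0$ on $[r,\infty)$, and linear in between. Consider the Lipschitz function
$$A_\epsilon(t)=\int_M\phi_\epsilon\big(d(\gamma(t),y)\big)\,dy.$$
For a unit vector $\xi\in T_xM$ let $c_\xi(s)=\exp_x(s\xi)$. Write the volume element in polar coordinates as $J(s,\xi)\,ds\,d\xi$, with $J=0$ beyond the cut point. The cut locus of $x$ and the metric spheres about $x$ have measure zero. So the first variation formula and dominated convergence give
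$$A_\epsilon'(t)=\frac1\epsilon\int_{r-\epsilon}^r\int\langle\gamma'(t),\xi\rangle\,J(\rho,\xi)\,d\xi\,d\rho.$$
On the other hand, integration by parts gives
$$\int_M\phi_\epsilon(d(x,\cdot))\,\triangle h_0=\frac1\epsilon\int_{r-\epsilon}^r\int\langle\nabla h_0,c_\xi'(\rho)\rangle\,J(\rho,\xi)\,d\xi\,d\rho.$$
We subtract the two identities and apply (\ref{e: angle}). When $r_{j+2}\le s\le\rho\le r$, the comparison of volume elements gives
$$J(\rho,\xi)\le C\,2^{j(n-1)}J(s,\xi).$$
Together with (\ref{e: G}), this yields
\begin{align*}
|A_\epsilon'(t)|&\le\int_{B(x,r)}|\triangle h_0|+C\sum_{j\ge0}2^{j(n-1)}\int_{B(x,r_j)}G_j\\
&\le C\,r^n\sum_{j\ge0}2^{-j}E_{r_j}(t).
\end{align*}
By (\ref{e: E}) and Minkowski's inequality, the last sum has norm at most $C$ in $L^2([-1,1])$. The sum does not depend on $\epsilon$, and $A_\epsilon(t)\to\vol(B(\gamma(t),r))$ as $\epsilon\to0$. This proves (\ref{e: main}).
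\end{proof}

\begin{remark}\label{rem: limit geodesic}
Let $\gamma:(-2,2)\to X$ be a minimizing geodesic in a limit space. Geodesics in $X$ do not branch \cite{De20}, so $\gamma|_{[-7/4,7/4]}$ is the only minimizing geodesic between its endpoints. It is therefore the limit of minimizing geodesics of $M_i$ whose endpoints converge to $\gamma(\pm\frac74)$. In particular, there are minimizing geodesics $\gamma_i:[-\frac32,\frac32]\to M_i$ converging to $\gamma$ on this interval.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor: noncollapsed}]
Let $\gamma_i$ be as in Remark \ref{rem: limit geodesic}. By (\ref{e: main}) and the Cauchy-Schwarz inequality,
$$\big|\vol(B(\gamma_i(s),r))-\vol(B(\gamma_i(t),r))\big|\le Cr^n|s-t|^{1/2}.$$
For large $i$ we also have $\vol(B(\gamma_i(t),r))\ge C^{-1}vr^n$. We divide by this volume and let $i\to\infty$.
\end{proof}

\section{Volume comparison in the collapsing case}

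Fix a smooth non-increasing function $\phi$ with $\phi=1$ on $[0,\frac12]$ and $\phi=0$ on $[1,\infty)$. For $0<r\le1$ define
$$m_r(x)=\int_M\phi\Big(\frac{d(x,y)}r\Big)\,dy,\qquad F_r=\log m_r.$$
By volume comparison,
\begin{equation}\label{e: F}
\big|F_r(x)-\log\vol(B(x,r))\big|\le C,\qquad|\nabla F_r|\le\frac Cr.
\end{equation}

\subsection{A transport estimate}

The gradient bound in (\ref{e: F}) degenerates as $r\to0$. The derivative of $F_r$ along a Sobolev vector field, however, has an integral bound independent of $r$. The cancellation is that of the DiPerna-Lions commutator estimate \cite{DL89}. Sobolev vector fields were used earlier, through their flows, in Bru\`e-Semola's proof of the constancy of dimension for RCD spaces \cite{BS20}.

\begin{lemma}
For any smooth vector field $V$ and any $0<r\le1$,
\begin{equation}\label{e: transport}
\int_M|\langle V,\nabla F_r\rangle|\le C\int_M|\nabla V|
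\end{equation}
and
\begin{equation}\label{e: transport heat}
P_{r^2}|\langle V,\nabla F_r\rangle|\le C\,P_{2r^2}|\nabla V|.
\end{equation}
\end{lemma}
\begin{proof}
Write $d=d(x,y)$. The divergence of $\phi(d/r)V(y)$ in the variable $y$ has integral zero. Adding this integral to the derivative of $m_r$, we get
\begin{align*}
\langle V,\nabla m_r\rangle(x)={}&\frac1r\int_M\phi'\Big(\frac dr\Big)\Big(\langle V(x),\nabla_xd\rangle+\langle V(y),\nabla_yd\rangle\Big)dy\\
&+\int_M\phi\Big(\frac dr\Big)\Div V(y)\,dy.
\end{align*}
For almost every $y$ there is a unique minimizing geodesic $c=c_{xy}$ from $x$ to $y$, and
$$\langle V(x),\nabla_xd\rangle+\langle V(y),\nabla_yd\rangle=\int_0^d\langle\nabla_{c'}V,c'\rangle\,ds.$$
Therefore
$$|\langle V,\nabla F_r\rangle|(x)\le C\fint_{B(x,r)}\bigg(\frac1r\int_{c_{xy}}|\nabla V|+|\nabla V|(y)\bigg)dy.$$
The segment inequality of Cheeger-Colding \cite[Theorem 2.11]{CC96} says that, for any $f\ge0$ and $z\in M$,
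$$\int_{B(z,2r)}\int_{B(z,2r)}\bigg(\int_{c_{xy}}f\bigg)dx\,dy\le Cr\vol(B(z,2r))\int_{B(z,4r)}f.$$
It follows that
\begin{equation}\label{e: transport local}
\int_{B(z,r)}|\langle V,\nabla F_r\rangle|\le C\int_{B(z,4r)}|\nabla V|.
\end{equation}
Now cover $M$ by balls $B(z_l,r)$ such that the balls $B(z_l,4r)$ have overlap at most $C$. Summing (\ref{e: transport local}) over $l$ gives (\ref{e: transport}). By (\ref{e: Harnack}), for any $x$ we have
$$\sup_{B(z_l,r)}H(x,\cdot,r^2)\le C\inf_{B(z_l,4r)}H(x,\cdot,2r^2).$$
Multiplying (\ref{e: transport local}) by this inequality and summing gives (\ref{e: transport heat}).
\end{proof}

\subsection{Comparison along a geodesic}

\begin{lemma}\label{lem: smoothed}
Let $\gamma:[-\frac32,\frac32]\to M$ be a minimizing geodesic, and let $Q_r=P_{r^2}F_r$ for $0<r\le1$. Then
$$\int_{-1}^1\Big|\frac d{dt}Q_r(\gamma(t))\Big|^2dt\le C.$$
\end{lemma}
\begin{proof}
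Fix $t\in[-1,1]$ and $\sigma\in[r^2,2r^2]$. We evaluate all functions at $\gamma(t)$, and write $D=D_{\sigma+r^2}(t)$. By (\ref{e: BE}), the bilinear form
$$\Gamma(f_1,f_2)=e^{2\Lambda r^2}P_{r^2}\langle\nabla f_1,\nabla f_2\rangle-\langle\nabla P_{r^2}f_1,\nabla P_{r^2}f_2\rangle$$
on Lipschitz functions is positive semi-definite. By (\ref{e: F}) we have $\Gamma(F_r,F_r)\le Cr^{-2}$, and by (\ref{e: Bochner}),
$$\Gamma(u_\sigma,u_\sigma)\le e^{2\Lambda(\sigma+r^2)}-|\nabla u_{\sigma+r^2}|^2\le CD.$$
So $|\Gamma(u_\sigma,F_r)|\le Cr^{-1}\sqrt D$. Applying (\ref{e: transport heat}) to $V=\nabla u_\sigma$, we obtain
$$|\langle\nabla u_{\sigma+r^2},\nabla Q_r\rangle|\le CP_{2r^2}|\nabla^2u_\sigma|+Cr^{-1}\sqrt D.$$
Since $|\nabla Q_r|\le C/r$, we can use (\ref{e: direction}) to replace $\nabla u_{\sigma+r^2}$ by $\gamma'(t)$. After squaring and applying Jensen's inequality, this gives
$$\langle\gamma'(t),\nabla Q_r\rangle^2\le CP_{2r^2}|\nabla^2u_\sigma|^2+Cr^{-2}D_{\sigma+r^2}(t)+C.$$
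We average over $\sigma\in[r^2,2r^2]$ and integrate in $t$. The lemma follows from (\ref{e: E}) and (\ref{e: defect}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: collapsed}]
Let $x\in X$ be $k$-regular and let $x_i\in M_i$ converge to $x$. Denote by $F^i_r$ and $Q^i_r$ the above functions on $M_i$. Put
$$c_k=\log\bigg(\frac1{\omega_k}\int_{\mathbb{R}^k}\phi(|\xi|)\,d\xi\bigg),$$
where $\omega_k$ is the volume of the unit ball in $\mathbb{R}^k$. We claim that
\begin{equation}\label{e: regular}
\lim_{r\to0}\,\limsup_{i\to\infty}\big|Q^i_r(x_i)-\log\vol(B(x_i,r))-c_k\big|=0.
\end{equation}

Let $R^i_r=F_r^i-\log\vol(B(x_i,r))-c_k$, so that the expression in (\ref{e: regular}) is $|P_{r^2}R^i_r(x_i)|$. Every renormalized limit measure on a tangent cone $\mathbb{R}^k$ is a multiple of the Lebesgue measure \cite{CC97}. Hence, for each fixed $A\ge1$,
$$\lim_{r\to0}\,\limsup_{i\to\infty}\sup_{B(x_i,Ar)}|R^i_r|=0.$$
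By (\ref{e: F}) we have $|R^i_r|\le C(1+d(x_i,\cdot)/r)$ on $M_i$. So, by (\ref{e: moment}), the complement of $B(x_i,Ar)$ contributes at most $C/A$ to $P_{r^2}|R^i_r|(x_i)$. Letting $A\to\infty$ proves the claim.

Now let $\gamma_i$ be as in Remark \ref{rem: limit geodesic}. Lemma \ref{lem: smoothed} gives
$$|Q^i_r(\gamma_i(s))-Q^i_r(\gamma_i(t))|\le C|s-t|^{1/2}.$$
We let $i\to\infty$ and then $r\to0$, and apply (\ref{e: regular}) at $\gamma(s)$ and $\gamma(t)$.
\end{proof}

\subsection{Mean oscillation of the volume}

To use (\ref{e: transport}) away from a geodesic, we need vector fields with prescribed divergence. The following is a version of Bogovskii's lemma with a constant independent of collapsing.

\begin{lemma}\label{lem: divergence}
Let $f\in L^2(M)$ vanish outside $B=B(z,1)$ and have integral zero. Then there is a $W^{1,2}$ vector field $V$, supported in $\overline{B(z,2)}$, such that
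$$\Div V=f,\qquad\|\nabla V\|_{L^2}\le C\|f\|_{L^2}.$$
\end{lemma}
\begin{proof}
We identify vector fields with $1$-forms. Let $\chi$ be a $1$-Lipschitz function with $0\le\chi\le1$, equal to $1$ on $B$ and to $0$ outside $B(z,2)$. Buser's inequality \cite{Bu82} bounds the first nonzero Neumann eigenvalue of $B$ below by $C^{-1}$. So
$$\Big|\int f\varphi\Big|\le C\|f\|_{L^2}\|\chi\,d\varphi\|_{L^2},\quad\forall\varphi\in C_0^\infty(M).$$
By the Riesz representation theorem, there is a form $\beta$ in the $L^2$ closure of the forms $\chi\,d\varphi$ such that $\|\beta\|_{L^2}\le C\|f\|_{L^2}$ and
$$\int\langle\beta,\chi\,d\varphi\rangle=-\int f\varphi,\quad\forall\varphi\in C_0^\infty(M).$$
Thus $V=\chi\beta$ satisfies $\Div V=f$. The identity $d(\chi^2d\varphi)=2d\chi\wedge\chi\,d\varphi$ passes to the limit and gives $dV=2d\chi\wedge\beta$. So $V$ has compact support, and $V$, $dV$ and $\Div V$ all lie in $L^2$. By elliptic regularity $V\in W^{1,2}$, and the Bochner formula gives
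$$\int|\nabla V|^2=\int\big(|dV|^2+|\Div V|^2-\Ric(V,V)\big)\le C\int f^2.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: BMO}]
If $r$ exceeds the radius of $B$, the integrand in (\ref{e: BMO}) is at most $C$ by volume comparison. Otherwise we rescale so that $B=B(z,1)$ and $r\le1$; this preserves the lower Ricci bound. Let
$$f=\Big(F_r-\fint_BF_r\Big)\mathbf{1}_B$$
and let $V$ be given by Lemma \ref{lem: divergence}. By approximation, (\ref{e: transport}) holds for $V$. Then
$$\int f^2=\int F_r\Div V=-\int\langle V,\nabla F_r\rangle\le C\int|\nabla V|\le C\vol(B)^{1/2}\|f\|_{L^2}.$$
So $\fint_Bf^2\le C$. Together with (\ref{e: F}), this gives (\ref{e: BMO}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: density}]
For fixed $r$, the estimate (\ref{e: BMO}) passes to the limit space. For almost every pair $(x,y)$ we have, as $r\to0$,
$$\log\frac{\nu(B(x,r))}{\nu(B(y,r))}=\big(k(x)-k(y)\big)\log r+\log\frac{\vartheta(x)}{\vartheta(y)}+o(1).$$
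Fatou's lemma shows that $k(x)=k(y)$ for almost every $(x,y)\in B\times B$, and gives the required bound.
\end{proof}

\section{Counterexamples to the Lipschitz rate}

In this section we prove Theorem \ref{thm: examples}. As in the examples of Colding-Naber \cite{CN12}, we deform a positively curved cross-section while fixing its volume form. The Ricci curvature along the geodesic then sees only the square of the speed of the deformation. We choose the deformation so that it changes the volume of balls to first order.

\subsection{A curvature estimate}

Consider a family of complete rotationally symmetric surfaces
$$g_a=\frac{dz^2}{W}+W\,d\theta^2,\qquad W=W(z,a),\quad a\in[0,1],$$
where $W$ is smooth, $z$ ranges over a fixed interval, and $W>0$ in its interior. We assume that, at each finite endpoint, $W=0$ and the fixed period of $\theta$ equals $4\pi/|W_z|$. Then the family extends smoothly over the poles. The area form is $dz\,d\theta$, and the Gauss curvature is $K=-\frac12W_{zz}$.

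We assume that $K\ge0$ and that, for some $L\ge1$,
\begin{equation}\label{e: profile}
|\partial_a\log W|\le L,\qquad|\partial_a^2\log W|\le L,\qquad W_{za}^2\le LWK,
\end{equation}
and
\begin{equation}\label{e: profile 2}
K(z,\cdot)\ge L^{-1}\,\mbox{ for every $z$ such that $W(z,\cdot)$ is not constant.}
\end{equation}
Let $a:\mathbb{R}\to[0,1]$ be a smooth function whose derivative has compact support. Define
$$\alpha(t)=-L^2\int_0^ta'(s)^2ds,\qquad f(t)=\exp\int_0^t\alpha(s)\,ds.$$

\begin{lemma}\label{lem: Ricci}
There is $\delta_0>0$, depending only on $L$ and the function $a(t)$, such that for $0<\delta\le\delta_0$ the complete metric
\begin{equation}\label{e: metric}
g=dt^2+\delta^2f(t)^2g_{a(t)}
\end{equation}
satisfies $\Ric\ge-2\alpha^2$.
\end{lemma}
\begin{proof}
It is enough to compute away from the poles. Let $e_0=\partial_t$, and let $e_1,e_2$ be the unit vectors in the directions of $z$ and $\theta$. Put $\beta=\frac12a'\,\partial_a\log W$. The slices $\{t=\mbox{const}\}$ have principal curvatures $\alpha-\beta$ and $\alpha+\beta$. The Gauss, Codazzi and Riccati equations give
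\begin{align*}
\Ric_{00}&=-2\alpha'-2\alpha^2-2\beta^2,\\
\Ric_{11}&=\frac K{\delta^2f^2}-\alpha'-2\alpha^2+(\partial_t\beta+2\alpha\beta),\\
\Ric_{22}&=\frac K{\delta^2f^2}-\alpha'-2\alpha^2-(\partial_t\beta+2\alpha\beta),\\
\Ric_{01}&=-\frac{a'\,W_{za}}{2\delta f\sqrt W},\qquad\Ric_{02}=\Ric_{12}=0.
\end{align*}
Let $S=\Ric+2\alpha^2g$. By (\ref{e: profile}), the function $\partial_t\beta+2\alpha\beta$ is bounded in terms of $L$ and $a(t)$. By (\ref{e: profile 2}), it vanishes unless $K\ge L^{-1}$. Moreover, $f\le1$ and $\alpha'\le0$. So, for a suitable $\delta_0$ and all $\delta\le\delta_0$,
$$S_{11},\,S_{22}\ge\frac K{2\delta^2f^2}.$$
By (\ref{e: profile}) again,
$$S_{00}\ge\frac32L^2a'^2,\qquad S_{01}^2\le\frac{La'^2K}{4\delta^2f^2}\le S_{00}S_{11}.$$
Hence $S\ge0$.
\end{proof}

The function $t$ is $1$-Lipschitz for the metric (\ref{e: metric}). So each curve on which $z$ and $\theta$ are constant is a line.

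We now choose $a(t)$. Fix a smooth function $\zeta:\mathbb{R}\to[0,1]$ with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. For $0<T\le1$ let
$$a(t)=c_0\sqrt T\,\zeta(t/T).$$
Then $\int a'^2=c_0^2\int\zeta'^2$ does not depend on $T$. We fix $c_0=c_0(L,\lambda)\in(0,1]$ so small that $2\alpha^2\le\min(\lambda,1)$. For $\delta\le\delta_0$ we then have $\Ric\ge-\lambda$, and
\begin{equation}\label{e: values}
a(0)=0,\quad f(0)=1,\quad a(T)=c_0\sqrt T,\quad|\log f(T)|\le T.
\end{equation}
In dimension $n$ we take the product of (\ref{e: metric}) with $\mathbb{R}^{n-3}$.

\subsection{The non-collapsing example}

\begin{proof}[Proof of Theorem \ref{thm: examples} {\rm(i)}]
Fix a nonzero function $\eta\in C_0^\infty((0,\frac1{16}))$ with $\eta\ge0$ and $|\eta''|\le1$. Let $\theta$ have period $2\pi$, and let
$$W=z+\frac z{1+z}+a\,\eta(z),\qquad z\ge0.$$
Then $W_z(0,a)=2$ and $z\le W\le3z$, so each $g_a$ is a complete metric on the plane. The curvature $K=(1+z)^{-3}-\frac a2\eta''$ is positive, and it is at least $\frac14$ on the support of $\eta$. This support is compact in $(0,\infty)$, so (\ref{e: profile}) and (\ref{e: profile 2}) hold for some $L$.

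The disc of radius $\rho$ about the pole of $g_a$ has area $2\pi z_a(\rho)$, where $z_a=z_a(\rho)$ is defined by
$$\rho=\int_0^{z_a}W^{-1/2}dz.$$
From $W\ge z$ we get $z_a(\rho)\ge\rho^2/4$. Differentiating in $a$ gives
\begin{equation}\label{e: first order}
\partial_az_a=\frac12W(z_a,a)^{1/2}\int_0^{z_a}\eta\,W^{-3/2}dz\ge0,
\end{equation}
and the inequality is strict when $\rho\ge\frac12$.

Now take $\delta=r\le\delta_0$ in (\ref{e: metric}), and let $\gamma$ be the line of poles. In every slice, the disc of radius $\rho$ about the pole has area at least $\pi\rho^2/2$, since this bound is invariant under scaling. Hence $\vol(B(\gamma(0),1))\ge v(n)>0$.

As $r\to0$, the metrics rescaled by $r^{-2}$ and based at $\gamma(t)$ converge smoothly to the product of $\mathbb{R}^{n-2}$ with $f(t)^2g_{a(t)}$. Therefore
$$\lim_{r\to0}\frac{\vol(B(\gamma(t),r))}{r^n}=\Phi(a(t),f(t)),$$
where
$$\Phi(a,f)=2\pi f^2\int_{\{\xi\in\mathbb{R}^{n-2}:\,|\xi|<1\}}z_a\Big(f^{-1}\sqrt{1-|\xi|^2}\Big)\,d\xi.$$
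The function $\Phi$ is positive, $C^1$ and independent of $T$. By (\ref{e: first order}) we have $\partial_a\Phi(0,1)>0$. So (\ref{e: values}) gives
$$\frac{\Phi(a(T),f(T))}{\Phi(0,1)}\ge1+2c\sqrt T$$
for all $T\le T_0$, where $c$ and $T_0$ are positive constants depending only on $n$ and $\lambda$. The assertion follows for all sufficiently small $r$.
\end{proof}

\subsection{The collapsing example}

\begin{proof}[Proof of Theorem \ref{thm: examples} {\rm(ii)}]
For $0<\epsilon\le\frac12$ let $\theta$ have period $2\pi\epsilon$. For $z\in[-1,1]$ put
$$q=\frac{\epsilon e^a}2,\qquad R=\sqrt{1-z^2+q^2},\qquad W=e^a(R-q).$$
Then $W_z=-e^az/R$. At $z=\pm1$ we have $W=0$ and $|W_z|=2/\epsilon$, so each $g_a$ is a smooth metric on $S^2$. Since $q\le1$,
$$K=\frac{e^a(1+q^2)}{2R^3}\ge\frac1{2\sqrt2}.$$
Using $\partial_aq=q$ and $\partial_aR=q^2/R$, we compute
$$\partial_a\log W=1-\frac qR,\qquad\partial_a^2\log W=-\frac qR+\frac{q^3}{R^3},\qquad W_{za}=W_z\Big(1-\frac{q^2}{R^2}\Big).$$
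As $0<q\le R$, the first two quantities lie in $[-1,1]$, and
$$\frac{W_{za}^2}W\le\frac{e^a(R-q)(R+q)^2}{R^6}\le\frac{4e^a}{R^3}\le8K.$$
So (\ref{e: profile}) and (\ref{e: profile 2}) hold with $L=8$ for every $\epsilon$.

In particular, the constant $\delta_0$ of Lemma \ref{lem: Ricci} is independent of $\epsilon$. We fix $\delta=\delta_0$, take base points with $t=z=0$, and let $X$ be a limit along a sequence $\epsilon\to0$. On $\{|z|<1\}$ we have $W\to e^a\sqrt{1-z^2}$ locally smoothly, and the $\theta$-circles shrink to points. The volume form of (\ref{e: metric}) is $\delta^2f^2\,dt\,dz\,d\theta$. So the corresponding open part of $X$ is the product of $\mathbb{R}^{n-3}$ with the smooth surface
$$dt^2+\delta^2f^2e^{-a}(1-z^2)^{-1/2}dz^2,$$
and $\nu$ is a constant multiple of the product of the Lebesgue measure with $f^2\,dt\,dz$. The density of $\nu$ with respect to the Riemannian measure is therefore
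\begin{equation}\label{e: density}
\mbox{const}\cdot f(t)\,e^{a(t)/2}\,(1-z^2)^{1/4}.
\end{equation}
The line $\gamma$ through the base point in the direction of $t$ lies in $\{z=0\}$, and so consists of $(n-1)$-regular points. By (\ref{e: density}) and (\ref{e: values}),
$$\lim_{r\to0}\frac{\nu(B(\gamma(T),r))}{\nu(B(\gamma(0),r))}=f(T)\,e^{a(T)/2}\ge\exp\Big(\frac{c_0}2\sqrt T-T\Big).$$
After decreasing $c$ and $T_0$ if necessary, the right hand side is at least $1+c\sqrt T$.
\end{proof}

\section{Further discussions}

Our results determine the optimal exponent in two situations: at all radii on non-collapsed limit spaces, and in the limit $r\to0$ at regular points of arbitrary limit spaces. They do not determine it at a fixed radius on a collapsed space, where Theorem \ref{thm: examples} only shows that it is at most $1/2$. The proof in Section 3 estimates the derivative of $\log\vol(B(\gamma(t),r))$ by a sum of the functions $E_{r_j}$ with the weights
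$$2^{j(n-1)}\,\frac{\vol(B(\gamma(t),2^{-j}r))}{\vol(B(\gamma(t),r))}.$$
Without a lower volume bound, the sum of these weights need not be uniformly bounded. Lemma \ref{lem: smoothed} avoids this difficulty by averaging over the center. We do not know whether the averaging can be removed.

Conjecture 3.3 of \cite{Na20} has a second part, which says that on a non-collapsed limit space the volume density is constant along the interior of a geodesic. We have not addressed it here. The examples in Theorem \ref{thm: examples} (i) do not contradict it, since there the manifold depends on the radius.

\end{document}
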